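# Computational Limits of Sparse Logistic Regression in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the linear model with well-conditioned design, the Lasso needs a sample size that is only logarithmic in the dimension $p$. The corresponding theory for logistic regression also asks that the linear predictor be bounded. We show that without such a bound, the gain from sparsity is lost almost entirely. Under a standard worst-case hypothesis on finding cliques, no polynomial-time estimator of the coefficient vector predicts appreciably better than a coin flip from $p^{1-\varepsilon}$ observations. This holds for polylogarithmic sparsity and for bounded, sub-Gaussian, nearly isotropic covariates. The estimator may be dense, and the bound extends to trees, ensembles, polynomial kernels and multi-index rules. For binary covariates, we prove that decision lists cannot be learned attribute-efficiently by linear classifiers. In both results the exponent of $p$ is optimal.

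**Key words and phrases:** Attribute-efficient learning, computational lower bound, decision list, high-dimensional model, logistic regression, sparsity.

## 1. A Review of Upper and Lower Bounds in the Literature

Let $(x_1,Y_1),\dots,(x_n,Y_n)$ be independent copies of a pair $(x,Y)$, with $x\in\mathbb R^p$ and $p$ much larger than $n$. In a generalized linear model, the law of $Y$ depends on $x$ through $x^T\beta^0$. If $\beta^0$ has at most $s$ nonzero entries, the usual estimator is
$$
\hat\beta:=\arg\min_{\beta\in\mathbb R^p}\Big\{\frac1n\sum_{i=1}^n\rho(Y_i,x_i^T\beta)+\lambda\|\beta\|_1\Big\},
$$
where $\rho$ is a convex loss. For least squares loss this is the Lasso of Tibshirani (1996). It can be computed in polynomial time, and under the compatibility condition its prediction error is of order $s\log p/n$, whatever the size of $\beta^0$; see Bühlmann and van de Geer (2011).

Other losses are treated by van de Geer (2008), Bach (2010), Negahban et al. (2012), and van de Geer and Müller (2012). The last paper carries the oracle inequalities over to quasi-likelihood and robust loss. Besides compatibility, it assumes bounded covariates (their Condition A1) and a bound $|x_i^T\beta^0|\le K_0$ (their Condition A2). For logistic loss the resulting constants grow exponentially in $K_0$. With Gaussian covariates no such bound is needed to estimate the direction of $\beta^0$; see Plan and Vershynin (2013) and Matsumoto and Mazumdar (2025). Exhaustive search over supports classifies well without it, for any design. One is thus led to ask whether a well-conditioned design is enough for efficient estimation, as it is in the linear model.

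Computational lower bounds have mainly been developed for least squares. Zhang, Wainwright and Jordan (2014), Foster, Karloff and Thaler (2015), Gupte, Vafa and Vaikuntanathan (2024), and Lin, Mirrokni and Woodruff (2026) treat estimators whose number of nonzero entries is restricted. For dense estimators, Buhai, Ding and Tiegel (2024) and Kelner et al. (2024) give evidence, based on average-case conjectures, that about $s^2$ observations are needed. Chandrasekaran, Meka and Stavropoulos (2025) show that random supports are easy, and they survey the remaining gap.

In learning theory, the noiseless form of our question is known as attribute-efficient learning of halfspaces. Its best-known special case, decision lists, was posed by Blum (1990). Lists of length $s$ are learned in polynomial time from about $p$ observations (Rivest, 1987) or from $2^{O(s)}\log p$ observations (Littlestone, 1988). Klivans and Servedio (2006) reduce the latter number at the price of superpolynomial time. Hancock et al. (1996) show that it is hard to find a nearly shortest consistent list. Servedio (2000) obtains cryptographic lower bounds for specially constructed classes, among them a class of long lists. Feldman (2014) records that neither an efficient algorithm nor a hardness result was known for sparse halfspaces.

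We prove lower bounds of order $p^{1-\varepsilon}$ on the sample size. They hold for well-conditioned designs, put no restriction on the support of the estimator, and rest on a worst-case hypothesis.

## 2. Logistic Regression and Polynomial-Time Procedures

We take $Y\in\{-1,1\}$ and
$$
\mathbb P(Y=1\mid x)=G(x^T\beta^0),\qquad G(t):=\frac1{1+e^{-t}}. \tag{2.1}
$$
The risk of a classifier $f$ is $R(f):=\mathbb P(f(x)\ne Y)$, evaluated at a new observation. The Bayes risk is $R^*:=\mathbb E\,G(-|x^T\beta^0|)$. We write $x^{(j)}$ for the $j$th coordinate of $x$.

We describe a method by the information about $x$ that its classifier uses.

**Definition 2.1.** A *summary* with $r$ indices and degree $d$ is a map
$$
\Phi(x)=\big(Wx,\ \operatorname{sign}P_1(x),\ \operatorname{sign}P_2(x),\dots\big),
$$
where $W$ is an $r\times p$ matrix and $P_1,P_2,\dots$ is a finite list of polynomials of degree at most $d$. Its risk is
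$$
R(\Phi):=\inf_\psi R(\psi\circ\Phi),
$$
the infimum being over all measurable $\psi$.

The function $\psi$ may depend on the unknown distribution, and it need not be computable.

### 2.1 Sparsity

Let $\mathcal P(p,s)$ be the set of distributions satisfying (2.1) with
$$
\|x\|_\infty\le1,\qquad \|\beta^0\|_0\le s,\qquad \|\beta^0\|_1\le 2^s,\qquad R^*\le p^{-3}.
$$
Here $\|\beta^0\|_0$ is the number of nonzero coefficients. The bound on $\|\beta^0\|_1$ ensures that $O(s)$ digits of each covariate suffice. The following standard benchmarks will serve for comparison.

**Lemma 2.1.** *Let $s\le p$ and $2\le n\le p^2$. Uniformly over $\mathcal P(p,s)$, exhaustive search over supports gives a linear classifier with expected risk $O(s\log p\log n/n+1/p)$. A linear classifier with expected risk $O(p\log n/n)$ can be computed in polynomial time.*

### 2.2 Running Time

A *polynomial-time procedure* is a randomized algorithm that receives $p$, a number $s\le p$ and the sample, and stops within $p^{c_0}$ steps for some constant $c_0$. It reads the binary digits of each covariate in order, at one step per digit. Its output consists of rational numbers, and polynomials are given by their coefficients. Only the running time limits the number of polynomials in a summary.

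### 2.3 Results in this Paper

Theorem 5.2 shows that no polynomial-time procedure finds a useful summary from $p^{1-\varepsilon}$ observations, although polylogarithmically many suffice for exhaustive search. Theorem 6.1 treats binary covariates and decision lists. It gives a negative answer to Blum's question for algorithms whose output is a linear classifier. Both theorems assume Condition C below.

### 2.4 Organization of the Paper

Section 3 lists methods covered by Definition 2.1, and Section 4 states the complexity hypothesis. Sections 5 and 6 contain the lower bounds for nearly isotropic and for binary design. Section 7 discusses what remains open. All proofs are collected in the Appendix.

## 3. Examples of Procedures

### 3.1 Estimators of the Coefficient Vector

An estimator $\hat\beta$ gives the summary $x^T\hat\beta$, with $r=1$. This covers the Lasso, nonconvex penalties, iterative thresholding, preconditioned methods and approximate posterior means. The link function may be refitted afterwards.

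### 3.2 Variable Selection and Dimension Reduction

Selecting $r$ variables, or $r$ linear combinations of them, gives a summary with $r$ indices. Any method may then be applied to the reduced data. Multi-index models and neural networks whose first layer has width $r$ are of this form.

### 3.3 Trees, Ensembles and Kernels

Classification trees, forests, boosted linear classifiers and networks of threshold units depend on $x$ only through signs of affine functions. So do Euclidean nearest neighbor rules. A classifier with a polynomial kernel of degree $d$ is the sign of one polynomial.

## 4. The Clique Condition

**Condition C.** There is no constant $c$ with the following property: for every $K$, some randomized algorithm decides in time $O(N^c)$, with error probability at most $1/3$, whether a graph on $N$ vertices has a clique of size $K$.

This is a randomized form of the conjecture $\mathrm W[1]\ne\mathrm{FPT}$. It follows from the randomized exponential time hypothesis; see Chen et al. (2006). In contrast with the planted clique conjecture, it concerns worst-case graphs. For polylogarithmic sparsity, exhaustive search takes quasi-polynomial time, so NP-hardness is not to be expected.

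## 5. Lower Bounds for Nearly Isotropic Design

Fix a rational $\alpha\in(0,1/2)$.

**Condition D.** For all $v\in\mathbb R^p$,
$$
\mathbb E\exp(v^Tx)\le\exp(\|v\|_2^2/2),\qquad\big|\mathbb E(v^Tx)^2-\alpha\|v\|_2^2\big|\le\|v\|_2^2/p .
$$

### 5.1 The Case of Least Squares Loss

We first recall what such a design gives in the linear model $Y_i=x_i^T\beta^0+\varepsilon_i$. Let $\mathbf X$ be the design matrix and $S_0$ the support of $\beta^0$. The compatibility constant is
$$
\phi^2:=\min\big\{|S_0|\,\|\mathbf X\beta\|_2^2/n:\ \|\beta_{S_0}\|_1=1,\ \|\beta_{S_0^c}\|_1\le3\big\}.
$$

**Theorem 5.1** (Bühlmann and van de Geer, 2011, Theorem 6.1). *If $\lambda\ge4\|\mathbf X^T\varepsilon\|_\infty/n$, the Lasso satisfies $\|\hat\beta-\beta^0\|_1\le4\lambda|S_0|/\phi^2$.*

Suppose that $\|x\|_\infty\le1$, that Condition D holds and that $s^2\log p=o(n)$. Hoeffding's inequality then gives $\phi^2\ge\alpha/2$ with probability tending to one. For sub-Gaussian errors, the error $|x^T(\hat\beta-\beta^0)|$ at any new point is therefore of order at most $s\sqrt{\log p/n}$. Theorem 5.2 of van de Geer and Müller (2012) gives the same rate for logistic loss when $K_0$ is fixed.

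### 5.2 Logistic Loss

**Theorem 5.2.** *Assume Condition C. Fix an integer $d\ge1$ and rationals $a>0$, $b\ge0$ with $a+b<1$. Consider a polynomial-time procedure which, from $n=\lfloor p^a\rfloor$ observations, computes a summary $\hat\Phi$ with at most $p^b$ indices and degree $d$.*

*Then there is a constant $c$ such that, for infinitely many $p$ and $s=\lceil(\log p)^c\rceil$, some distribution in $\mathcal P(p,s)$ satisfies Condition D and*
$$
\mathbb E\,R(\hat\Phi)\ge\tfrac12-\alpha .
$$

**Remark 5.1.** Take $b=0$ and $a=1-\varepsilon$. For every polynomial-time estimator $\hat\beta$, the rule $\operatorname{sign}(x^T\hat\beta)$ then has risk near $1/2$, while the Bayes risk is near zero. In particular, $G(x^T\hat\beta)$ is inconsistent. By Lemma 2.1, the restriction $a<1$ cannot be relaxed to any $a>1$.

**Remark 5.2.** The covariates are bounded, the loss is convex, the link is canonical, the compatibility constant stays away from zero, and $s$ is far below $\sqrt{n/\log p}$. What is missing from the assumptions of van de Geer and Müller (2012) is a fixed bound $K_0$, and with it the lower bound on the variance function. The theorem shows that no other penalty or algorithm for computing $\hat\beta$ makes up for this.

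**Remark 5.3.** Large coefficients are unavoidable in such a result, since $\ell_1$-constrained logistic regression has excess logistic risk $O(\|\beta^0\|_1\sqrt{\log p/n})$. In our construction, the observations responsible for Condition D lie where the link is saturated. The other observations have very small norm.

**Remark 5.4.** The proof associates a linear system with a graph. A clique gives a solution of polylogarithmic support. Without a clique, every nonzero solution has almost $p$ nonzero entries. Noise along the equations of the system forces a good linear predictor to be a solution. We also perturb each covariate with a small probability $\nu$. The few active variables are then never perturbed in the sample, whereas a dense predictor meets a perturbation at almost every new point.

The encoding of local consistency by linear equations goes back to Arora et al. (1997), and noise along the equations plays the part of folding in Khot and Saket (2008). A weak signal combined with sparse noise is used by Diakonikolas et al. (2011) and by Bhattacharyya, Ghoshal and Saket (2018) for agnostic learning. Additively separable codes are used to create gaps by Lin and Zheng (2026). Our system is built from the expanders of Guruswami, Umans and Vadhan (2009). Its gap is large enough to allow $\nu\ll1/(ns)$, and this is what gives a bound on the sample size in a correctly specified model.

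## 6. Lower Bounds for Binary Design

A *decision list* of length $s$ on $\{0,1\}^p$ is a sequence $(j_1,y_1),\dots,(j_s,y_s)$ with $y_k\in\{-1,1\}$. Its value is $y_k$ for the first $k$ with $x^{(j_k)}=1$, and it is $1$ if there is no such $k$. Every decision list is a linear classifier, with geometrically decreasing coefficients.

**Theorem 6.1.** *Assume Condition C, and fix a rational $a\in(0,1)$. Consider a polynomial-time procedure which, from $n=\lfloor p^a\rfloor$ observations, computes a classifier $\hat f$ equal to $1$ if $\hat\beta_0+x^T\hat\beta>0$ and to $-1$ otherwise.*

*Then there is a constant $c$ such that, for infinitely many $p$ and $s=\lceil(\log p)^c\rceil$, there is a distribution of $(x,Y)$ for which:*

1. *$x\in\{0,1\}^p$, and all eigenvalues of $\operatorname{Cov}(x)$ are at least $1/18$;*
2. *$Y$ is the value at $x$ of a decision list of length at most $s$;*
3. *$\mathbb E\,R(\hat f)\ge1/s$.*

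**Remark 6.1.** Hence, for no $\varepsilon>0$ can such a procedure guarantee risk $\eta$ from $\operatorname{poly}(s,1/\eta)\,p^{1-\varepsilon}$ observations. This includes procedures that output a decision list of any length. Likewise, no polynomial-time online algorithm with linear hypotheses has mistake bound $\operatorname{poly}(s)\,p^{1-\varepsilon}$. Indeed, one of its hypotheses chosen at random would contradict the theorem.

**Remark 6.2.** The distributions in the proof are within total variation distance $e^{-p}$ of members of $\mathcal P(p,s)$. So for logistic regression with well-conditioned binary design, no polynomial-time estimator of $\beta^0$ attains a polynomial rate in $n$ when $n=\lfloor p^a\rfloor$. Exhaustive search attains $1/n$ up to logarithmic factors.

## 7. Conclusion

For least squares, a well-conditioned design makes the statistical benefit of sparsity available in polynomial time. Under Condition C this is false for logistic regression, where estimators of the coefficient vector need almost as many observations as variables.

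Our bounds concern prediction at a new observation. They do not cover classifiers given by arbitrary circuits. In particular, Blum's question with no restriction on the form of the output is not settled here. We also leave open whether Theorem 5.2 holds for bounded sparsity, or for coefficients of polynomial size.

## Appendix: Proofs

### A.1 Proof of Lemma 2.1

Since $1/G(-1)<4$, we have $\mathbb P(Yx^T\beta^0<1)\le4R^*$. So with probability at least $1-4/p$, all observations satisfy $Y_ix_i^T\beta^0\ge1$. Round the covariates to within $2^{-s}/4$. Linear programming then finds $\beta$ with $\|\beta\|_1\le2^s$ and margin at least $3/4$ on the rounded sample. Such a $\beta$ classifies the exact sample correctly. By trying all supports, we can also require $\|\beta\|_0\le s$.

The two classes of halfspaces have VC dimension $p$ and $O(s\log p)$. In a class of VC dimension $V$, a classifier without training errors has risk $O((V\log n+\log(1/\delta))/n)$ with probability $1-\delta$ (Blumer et al., 1989). Take $\delta=1/n$, and note that $1/p\le p/n$. ∎

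### A.2 A System of Local Constraints

Let $\varepsilon:=1-a-b$, with $b=0$ for Theorem 6.1, and let $A:=\lceil16/\varepsilon\rceil$. Fix $K\ge3$ and a loopless graph with at least one edge and vertex set $V$ of size $N$. Put
$$
p:=N^{A+3},\qquad M:=N^{A-1}\ge p^{1-\varepsilon/4}.
$$
Let $\nu$ be the power of two in $[p^{-a-\varepsilon/2},2p^{-a-\varepsilon/2})$. Then
$$
n\nu\le2p^{-\varepsilon/2},\qquad \nu M\ge p^{b+\varepsilon/4}. \tag{A.1}
$$
Throughout, $N$ is sufficiently large. Terms $o(1)$ and polylogarithmic bounds may depend on $K$, but exponents of running times do not. A *$\rho$-random subset* contains each element independently with probability $\rho$.

**Lemma A.1.** *With probability $1-o(1)$, one can construct in time $O(p)$ an abelian group $\Gamma$ with $|\Gamma|\le N^{A+o(1)}$ and polylogarithmically many maps $h_1,\dots,h_D:V\to\Gamma$ with the following property. For every $S\subset\Gamma\times V$ with $|S|\le M$,*
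$$
\frac1D\sum_{t=1}^D\big|\{u+h_t(v):(u,v)\in S\}\big|\ge(1-\gamma)|S|,\qquad\gamma:=\frac8{\log_2N}.
$$

*Proof.* We use Theorem 3.3 of Guruswami, Umans and Vadhan (2009), which reads as follows. Let $U$ be the space of polynomials over $\mathbb F_q$ of degree less than $l$, and let $E$ be irreducible of degree $l$. For positive integers $k,m$ and $y\in\mathbb F_q$, put
$$
\Lambda_y(f):=\big((f^{k^j}\bmod E)(y)\big)_{j=0}^{m-1}.
$$
Then every $S\subset U$ with $|S|\le k^m$ satisfies
$$
\sum_{y\in\mathbb F_q}|\Lambda_y(S)|\ge\big(q-(l-1)(k-1)m\big)|S|. \tag{A.2}
$$
When $q$ and $k$ are powers of two, $\Lambda_y$ is $\mathbb F_2$-linear, as noted by Cheraghchi (2010).

Let $q_0$ be the power of two in $[\log_2^3N,2\log_2^3N)$, and take
$$
k=q_0^A,\quad q=q_0^{A+1},\quad m_0=\lceil\log_qN\rceil,\quad m=Am_0,\quad l=m+m_0 .
$$
Then $k^m\ge N^{A^2/(A+1)}\ge M$ and $q^m\le(qN)^A$. Also $l\le\log_2N$, so $lkm/q\le1/\log_2N$. The polynomial $E$ is found by random trials.

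Fix an $\mathbb F_2$-subspace $U_y\subset\ker\Lambda_y$ with $q^{m_0}$ elements. A uniformly random $\mathbb F_2$-subspace $\Gamma\subset U$ with $q^m$ elements is complementary to $U_y$ with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. So with probability at least $1/7$, it is complementary to at least $q/8$ of the $U_y$. We make $N$ attempts to find such a $\Gamma$, and we keep only the corresponding $y$.

Embed $V$ in a complement of $\Gamma$, and let $h_y(v)$ be the projection of $v$ on $\Gamma$ along $U_y$. The map $(u,v)\mapsto u+v$ is injective, and $\Lambda_y(u+v)=\Lambda_y(u+h_y(v))$. Hence $u+h_y(v)$ takes at least as many values on $S$ as $\Lambda_y(u+v)$ does. By (A.2), the latter number falls short of $|S|$ by at most $|S|/\log_2N$ on average over all $y$. Restricting to the retained $y$ costs a factor of at most $8$. ∎

Call $t\in\{1,\dots,D\}^K$ a *seed*. For each pair $e=\{i,j\}\subset\{1,\dots,K\}$ and each choice of $(t_k)_{k\notin e}$, we create a *block* $B(e,t)$. It is a separate copy of
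$$
\{(u,v_i,v_j):\ u\in\Gamma,\ v_i\text{ and }v_j\text{ adjacent}\},
$$
and it does not depend on $t_i,t_j$. Its elements are called *labels*. The number $s_1$ of blocks is polylogarithmic, and their union $Z$ has at most $N^{A+2+o(1)}$ elements. We fix one block $B_0$.

The *fingerprint* of $z=(u,v_i,v_j)\in B(e,t)$ under the seed $t$ is
$$
F_t(z):=u+h_{t_i}(v_i)+h_{t_j}(v_j).
$$
A *link* is a triple $(t,e,e')$ where $e$ and $e'$ have exactly one index $i$ in common. It leads from $B=B(e,t)$ to $B'=B(e',t)$, and it carries the map
$$
\pi(z):=(F_t(z),v_i),\qquad z\in B\cup B'.
$$
There are polylogarithmically many links.

A clique $(v_1,\dots,v_K)$ determines one *true label* in each block, namely
$$
\Big(\sum_{k\notin e}h_{t_k}(v_k),\,v_i,\,v_j\Big).
$$
Along every link, the two true labels have the same image under $\pi$.

Given subsets $S_B\subset B$ and a link from $B$ to $B'$, call $z\in S_B$ an *orphan* if no other element of $S_B\cup S_{B'}$ has the same image under $\pi$. Put $\kappa:=1/(4K^3)$.

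**Lemma A.2.** *Suppose that there is no $K$-clique. Let the sets $S_B$ have size at most $M$ and not all be empty. Then for some link, $m:=\max(|S_B|,|S_{B'}|)$ is positive and there are at least $\kappa m$ orphans.*

*Proof.* Define the loss of $B$ under $t$ as $1-|F_t(S_B)|/|S_B|$, or as zero if $S_B$ is empty. For a block belonging to the pair $\{i,j\}$, the average loss over $(t_i,t_j)$ is at most $2\gamma$. To see this, apply Lemma A.1 to $(u,v_i)\mapsto u+h_{t_i}(v_i)$ for each fixed $v_j$. Then apply it to the resulting subset of $\Gamma\times V$.

After renumbering indices, assume that the set in $B(\{1,2\},t^0)$ is nonempty. Draw $t$ uniformly, and put
$$
t^k:=(t_1,\dots,t_k,t^0_{k+1},\dots,t^0_K),\qquad B_k:=B(\{k-1,k\},t^k),\qquad2\le k\le K.
$$
Add up the losses of $B_k$ under $t^k$ for $k<K$, and of $B(e,t)$ under $t$ for all $e$. Each block is independent of the two seed coordinates entering its fingerprint. So the sum has expectation at most $2K^2\gamma\le1/4$. Fix $t$ for which it is at most $1/4$.

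Suppose that the conclusion fails. The link $(t^k,\{k-1,k\},\{k,k+1\})$ leads from $B_k$ to $B_{k+1}$. At least half of the elements of $S_{B_k}$ have a fingerprint that is unique in this set. They would be orphans if $S_{B_{k+1}}$ were empty. By induction from $k=2$, the set $S_{B_K}$ is nonempty. Thus $m^*:=\max_e|S_{B(e,t)}|>0$.

Call an element of $\Gamma$ *bad* if, under $t$, it is the fingerprint of two labels in the same set $S_{B(e,t)}$, or of an orphan of a link with seed $t$. There are fewer than $K^3$ such links. So the number of bad elements is at most $m^*/4+K^3\kappa m^*=m^*/2$. The largest set has at least $3m^*/4$ fingerprints, and one of them, say $u^*$, is not bad.

A label in $S_{B(e,t)}$ with fingerprint $u^*$ is unique in that set and is not an orphan. For every other pair $e'$ meeting $e$, the set $S_{B(e',t)}$ therefore has a label with fingerprint $u^*$ and the same vertex at the common index. Continuing in this way, we find exactly one such label for every pair, and these labels agree at common indices. They define pairwise adjacent vertices $v_1,\dots,v_K$, a contradiction. ∎

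Let $C$ be the matrix with columns indexed by $Z$ and one row for each link and each $\omega\in\Gamma\times V$. This row represents the linear form
$$
w\mapsto\sum_{z\in B:\,\pi(z)=\omega}w_z-\sum_{z\in B':\,\pi(z)=\omega}w_z .
$$
There are at most $p$ rows. Put
$$
J:=\lceil s_1\log^2p\rceil,\qquad\tau:=(2p)^{-J}.
$$
Thus $\tau$ is smaller than every fixed power of $1/p$, and $\log(1/\tau)$ is polylogarithmic.

**Lemma A.3.** *Suppose that there is no $K$-clique. If $\|w\|_\infty=1$ and $\|Cw\|_\infty<\tau$, then $|w_z|\ge\tau$ for more than $M$ labels $z$.*

*Proof.* Suppose not. Put $\theta_j:=(2p)^{-j}$ and $S_B^j:=\{z\in B:|w_z|\ge\theta_j\}$ for $0\le j\le J$. There is a $j<J$ with
$$
|S_B^{j+1}|\le(1+\kappa/3)|S_B^j|\quad\text{for all }B. \tag{A.3}
$$
Otherwise $\prod_B(1+|S_B^j|)$ would grow by a factor of at least $1+\kappa/6$ at each of $J$ steps, and would exceed $(p+1)^{s_1}$.

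Apply Lemma A.2 to the sets $S_B^j$. Passing from $j$ to $j+1$ adds at most $2\kappa m/3$ labels to the two sets of the link obtained. Orphans have distinct images, so one of them remains an orphan. The corresponding entry of $Cw$ has absolute value at least $\theta_j-p\theta_{j+1}=\theta_j/2\ge\tau$, a contradiction. ∎

### A.3 Proof of Theorem 5.2

**Step 1: a distribution that can be simulated.** Identify $Z$ with a subset of $\{2,\dots,p\}$, and extend vectors indexed by $Z$ by zero. Let $\mathbf 1_0$ be the indicator of $B_0$, and put $\delta:=\tau^{4d+1}$.

Let $g$ and $u$ have independent entries uniform on $[-1,1]$, indexed by the rows of $C$ and by $Z$. Let $T$ be an independent $\nu$-random subset of $Z$, and put
$$
\xi:=p^{-3}(C^Tg+u_T),
$$
where $u_T$ is $u$ with the entries outside $T$ set to zero. Generate $(x,\tilde Y)$ as follows.

- With probability $\alpha$, let $x$ be uniform on $\{-1,1\}^p$, and let $\tilde Y:=x^{(1)}$.
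- Otherwise, let $\tilde Y$ be an independent random sign, and let $x:=\xi+p^{-3}\delta\tilde Y\mathbf 1_0$.

In the second case $x$ is symmetric and $\|x\|_2^2\le4p^{-3}$. Hence $\|x\|_\infty\le1$ and Condition D holds.

**Step 2: a clique gives a sparse logistic model.** Suppose that there is a $K$-clique, and let $w^*$ be the indicator of its true labels. Then $Cw^*=0$ and $\mathbf 1_0^Tw^*=1$. With $\mathbf e_1$ the first unit vector, put
$$
\beta^0:=p^4\delta^{-1}\big(w^*+(s_1+1)\mathbf e_1\big),
$$
and draw $Y$ according to (2.1).

In the first case of Step 1, $\tilde Yx^T\beta^0\ge p$. In the second case,
$$
x^T\beta^0=p\big(\tilde Y+\delta^{-1}u_T^Tw^*\big).
$$
This equals $p\tilde Y$ if $T$ contains no true label. If $T$ does contain one, its absolute value is below $p$ with conditional probability at most $\delta$. Consequently
$$
R^*\le e^{-p}+\delta,\qquad\mathbb P(Y\ne\tilde Y)\le s_1\nu+e^{-p}=o(1/n), \tag{A.4}
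$$
where we used (A.1). So the law of $(x,Y)$ lies in $\mathcal P(p,\lceil(\log p)^c\rceil)$ for a suitable constant $c$ depending on $K$.

**Step 3: a check on summaries.** Given a summary $\Phi$, set the variables outside $Z$ to zero in $W$ and in the $P_j$. Let $\|P\|$ be the largest absolute value at $0$ of a partial derivative of $P$ of any order, including order zero. On the unit cube,
$$
|P(x)-P(x')|\le d(p+1)^d\,\|P\|\,\|x-x'\|_\infty . \tag{A.5}
$$
Draw fresh $T,g,u$, and compute $\tilde\xi$ with $\|\tilde\xi-\xi\|_\infty\le\tau^{4d}$. We say that $\Phi$ *passes* if both of the following hold.

- (i) There are $g',u'$ with entries bounded by $p/\tau$ in absolute value such that $W\mathbf 1_0=W(C^Tg'+u'_T)$.
- (ii) $|P_j(\tilde\xi)|\ge\tau^{3d}\|P_j\|$ for all $j$.

The check takes polynomial time, since (i) is a linear program.

**Step 4: passing implies large risk.** Suppose that there is a clique. We claim that, uniformly in $\Phi$,
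$$
R(\Phi)\ge\frac{1-\alpha}2\,\mathbb P(\Phi\text{ passes})-o(1). \tag{A.6}
$$
For each $T$, choose $(g',u')$ as in (i), or take them zero if there is no solution. For $y=\pm1$ put
$$
\xi^y:=\xi+p^{-3}\delta y\,(\mathbf 1_0-C^Tg'-u'_T).
$$
This is the covariate vector of the second case of Step 1 with $\tilde Y=y$, except that $(g,u)$ has been shifted. The shift moves each of at most $2p$ uniform variables by at most $\delta p/\tau$. It therefore changes the law by $o(1)$ in total variation.

If $\Phi$ passes, then $W\xi^1=W\xi^{-1}$. Moreover $\|\xi^y-\xi\|_\infty\le\delta/\tau=\tau^{4d}$. By (ii) and (A.5), each $P_j$ then has the same sign at $\xi^1$ and $\xi^{-1}$. So $\Phi(\xi^1)=\Phi(\xi^{-1})$, and any classifier based on $\Phi$ errs on one of the two points. Together with (A.4), this proves (A.6).

**Step 5: without a clique, every summary passes with probability $1-o(1)$.** Here we consider summaries with $r\le p^b$ indices and at most $p^{c_0}$ polynomials.

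We start with (i). As $w$ ranges over the row space of $W$, the set $\{z:|w_z|\ge\tau\}$ is determined by the signs of at most $2p$ affine functions on $\mathbb R^r$. There are at most $(4p+1)^r$ such sign patterns. By (A.1), with probability at least
$$
1-(4p+1)^re^{-\nu M}=1-o(1),
$$
the set $T$ meets each of these sets that has more than $M$ elements. Lemma A.3 and homogeneity then give, for all $w$ in the row space,
$$
|w^T\mathbf 1_0|\le p\|w\|_\infty\le\frac p\tau\big(\|Cw\|_1+\|w_T\|_1\big).
$$
For $w=W^Tv$, the right side is the support function at $v$ of the compact convex set of all vectors $W(C^Tg'+u'_T)$ allowed in (i). Hence this set contains $W\mathbf 1_0$.

For (ii), fix one polynomial $P$. We may assume $\|P\|=1$, and we let $k$ be an order of differentiation at which this value is attained. We may also assume that $T$ contains $d$ independent $(\nu/d)$-random sets $T_1,\dots,T_d$.

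The $k$th derivative of $P$ at $0$ is a $k$-linear form whose largest entry has absolute value $1$. If $k\ge1$, fix its last $k-1$ indices at such an entry. This leaves a vector $w$ with $\|w\|_\infty=1$. By Lemma A.3, except with probability $e^{-\nu M/d}$, there is a direction whose inner product with $w$ is at least $\tau$ in absolute value, and which is either a row of $C$ or a unit vector indexed by $T_1$. Insert this direction as first argument. The resulting $(k-1)$-linear form has an entry of absolute value at least $\tau$. Repeat the argument with $T_2,\dots,T_k$.

It follows that, except with probability $de^{-\nu M/d}$ over $T$, the polynomial
$$
Q(g,u):=P\big(p^{-3}(C^Tg+u_T)\big)
$$
has a partial derivative at $0$ of absolute value at least $(\tau p^{-3})^d$. This derivative involves at most $d$ variables. By equivalence of norms on polynomials of degree at most $d$ in $d$ variables, the supremum of $|Q|$ over the cube is at least $c_d(\tau p^{-3})^d$, where $c_d>0$ depends only on $d$.

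We now use the inequality of Brudnyi and Ganzburg (1973). For a polynomial $Q$ of degree at most $d$ on a convex body in $\mathbb R^l$, and a subset $\Omega$ of relative volume $\mu>0$,
$$
\sup|Q|\le(4l/\mu)^d\sup_\Omega|Q| .
$$
Here $l\le2p$. So the event $|Q|\le\tau^d\sup|Q|$ has probability at most $8p\tau$. Outside this event,
$$
|P(\xi)|\ge c_d\tau^{2d}p^{-3d}\ge2\tau^{3d},
$$
and (A.5) gives the inequality in (ii). Both exceptional probabilities are smaller than every fixed power of $1/p$. A union bound over the polynomials completes the step.

**Step 6: an algorithm for cliques.** Suppose that a procedure violates the theorem. Given a graph, simulate $n$ copies of $(x,\tilde Y)$. Run the procedure with $s$ as in Step 2, and apply the check to its output. An output of the wrong form is replaced by a constant summary.

The simulation needs only polynomially many digits of the uniform variables. Indeed, in the second case of Step 1, each coordinate in $Z$ has a density bounded by $p^3$. With $3p^{c_0}$ digits, where we take $c_0\ge1$, the first $p^{c_0}$ digits of all covariates are therefore correct with probability $1-o(1)$.

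Without a clique, the output passes with probability $1-o(1)$, by Step 5. With a clique, (A.4) shows that the simulated sample is within total variation distance $o(1)$ of a sample from the model of Step 2. The expected risk of the output is then at most $1/2-\alpha+o(1)$. By (A.6), it passes with probability at most
$$
\frac{1-2\alpha}{1-\alpha}+o(1)\le1-\alpha+o(1).
$$
Repeat this $\lceil3/\alpha\rceil$ times, and report a clique if some check fails. The error probability is less than $1/3$. The running time is $O(p^{c_1})=O(N^{c_1(A+3)})$, where $c_1$ does not depend on $K$. This contradicts Condition C. ∎

### A.4 Proof of Theorem 6.1

We replace the equations $Cw=0$ by inequalities between successive levels of a decision list. The next lemma extracts information from such inequalities. For $f\in\mathbb R^\Omega$ and $T\subset\Omega$, write $f(T):=\sum_{\omega\in T}f_\omega$. Let
$$
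\mathcal R:=\{2^{-k}:1\le k\le\log_2(4p)\}.
$$

**Lemma A.4.** *Let $|\Omega|\le p$, $f,f'\in\mathbb R^\Omega$ and $\eta\le1/32$. Suppose that for every $\rho\in\mathcal R$, a $\rho$-random subset $T$ satisfies*
$$
\mathbb P\big(f(T)\le-1\big)\le\eta,\qquad\mathbb P\big(f'(T)-f(T)\le-1\big)\le\eta .
$$
*For $\theta\ge4$, let $S:=\{f\ge\theta\}$ and $S':=\{f'\ge\theta/(2p)\}$. Then $|S\setminus S'|\le32\eta|S'|$.*

*Proof.* We may assume that $U:=S\cup S'$ is nonempty. Choose $\rho\in\mathcal R$ with $1/4<\rho|U|\le1/2$. Then $T$ misses $U$ with probability at least $1/2$. Since $T\cap U$ and $T\setminus U$ are independent, the first assumption gives $\mathbb P(f(T\setminus U)\le-1)\le2\eta$.

With probability at least $|S\setminus S'|/(8|U|)$, the set $T\cap U$ consists of a single point of $S\setminus S'$. If also $f(T\setminus U)>-1$, then $f(T)>\theta-1$ and $f'(T)\le\theta/2$, so that $f'(T)-f(T)\le-1$. The second assumption now gives
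$$
(1-2\eta)\frac{|S\setminus S'|}{8|U|}\le\eta .
$$
Hence $|S\setminus S'|\le16\eta(|S\setminus S'|+|S'|)$, and the claim follows. ∎

**Step 1: the tests.** Put
$$
\lambda:=2p,\qquad L:=J+1,\qquad H:=\lceil3L\log_2\lambda\rceil,\qquad\eta:=\frac1{s_1\log p}.
$$
We use vectors $v$ with entries in $\{-1,0,1\}$. They have $H+1$ auxiliary coordinates, with unit vectors $\mathbf o_0,\dots,\mathbf o_H$. They also have a coordinate $(z,i)$ for each label $z$ and each *level* $1\le i\le L$. For $U\subset Z$, let $[U]_i$ be the indicator of $U\times\{i\}$. For each block, we add a *trivial link* with $B'=B$ and $\pi$ the identity.

A *test* is one of the following distributions of $v$.

- (T1) $v=\mathbf o_k-\sum_{j<k}\mathbf o_j$, for $0\le k\le H$.
- (T2) $v=[B_0]_1-\mathbf o_H$.
- (T3) $v=\mathbf o_0+[B\cap\pi^{-1}T]_i$.
- (T4) $v=\mathbf o_0+[B'\cap\pi^{-1}T]_{i+1}-[B\cap\pi^{-1}T]_i$.
- (T5) $v=\mathbf o_0+\zeta$, where the entries $\zeta_{z,i}$ are independent, equal to $1$ and $-1$ with probability $\nu/2$ each and to zero otherwise. The auxiliary entries of $\zeta$ are zero.

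There is one test (T3) and one test (T4) for each link, each $i<L$ and each $\rho\in\mathcal R$. In these, $T$ is a $\rho$-random subset of the range of $\pi$. The total number $s_2$ of tests is polylogarithmic.

**Step 2: without a clique, every $w$ has $\mathbb P(w^Tv\le0)>\eta$ in some test.** Suppose that some $w$ does not. It then satisfies $w^Tv>0$ in the deterministic tests (T1) and (T2). By (T1), we may rescale so that $w^T\mathbf o_0=1$, and then $w^T\mathbf o_H\ge2^{H-1}$. Put $\theta_i:=\lambda^{3(L-i)}$ and
$$
S_B^i:=\{z\in B:w_{z,i}\ge\theta_i\},\qquad\tilde S_B^i:=\{z\in B:w_{z,i}\ge\theta_i/\lambda^2\}.
$$
Since $2^{H-1}\ge p\theta_1$, test (T2) shows that $S^1_{B_0}$ is nonempty.

At most $M$ coordinates satisfy $|w_{z,i}|\ge1$. Otherwise, one of them is in the support of $\zeta$ with probability at least $1-e^{-\nu M}$. Given the support, its contribution is at most $-1$ with probability $1/2$. Independently, the remaining contributions have a nonpositive sum with probability at least $1/2$. So (T5) would fail with probability at least $1/4-o(1)>\eta$. In particular, $|S_B^i|\le M$ for all $B$ and $i$.

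For $i<L$, Lemma A.4 applied to the trivial link gives
$$
|\tilde S_B^i\setminus S_B^{i+1}|\le32\eta\,|S_B^{i+1}|. \tag{A.7}
$$
Next take for $f$ and $f'$ the negative and positive parts of $(w_{z,i})_{z\in B}$. The first assumption of the lemma is trivial, and the second is (T3). This gives
$$
\#\{z\in B:w_{z,i}\le-\theta_i/\lambda\}\le32\eta\,|\tilde S_B^i|. \tag{A.8}
$$

By (A.7), $|S_B^i|\le|\tilde S_B^i|\le(1+32\eta)|S_B^{i+1}|$. So every $S^i_{B_0}$ is nonempty. Also $(1+32\eta)^{s_1}=1+o(1)$. Thus, if some set grows by a factor of more than $1+\kappa/3$ from one level to the next, then $\prod_B(1+|S_B^i|)$ grows by a factor of at least $1+\kappa/7$. As in (A.3), there is consequently a level $i<L$ with
$$
|S_B^{i+1}|\le(1+\kappa/3)|S_B^i|\quad\text{for all }B. \tag{A.9}
$$

Apply Lemma A.2 at this level. We get a link with at least $\kappa m$ orphans, where $m=\max(|S_B^i|,|S_{B'}^i|)>0$. Define
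$$
f_\omega:=\sum_{z\in B:\,\pi(z)=\omega}w_{z,i},\qquad f'_\omega:=\sum_{z\in B':\,\pi(z)=\omega}w_{z,i+1}.
$$
By (A.7)–(A.9), only $O(\eta m)$ labels in $B$ have $w_{z,i}\le-\theta_i/\lambda$. So for all but $O(\eta m)$ orphans, the image $\omega$ satisfies
$$
f_\omega\ge\theta_i-p\theta_i/\lambda=\theta_i/2 .
$$
On the other hand, if $\omega\notin\pi(S_{B'}^{i+1})$, then $f'_\omega\le p\theta_{i+1}<\theta_i/(2\lambda)$. Lemma A.4 with $\theta=\theta_i/2$ therefore shows that all but $O(\eta m)$ orphans have their image in $\pi(S_{B'}^{i+1})$.

These images are distinct, and none lies in $\pi(S_{B'}^i)$. Hence
$$
|S_{B'}^{i+1}\setminus S_{B'}^i|\ge\kappa m-O(\eta m).
$$
But by (A.7) and (A.9),
$$
|S_{B'}^{i+1}\setminus S_{B'}^i|=|S_{B'}^{i+1}|-|S_{B'}^i|+|S_{B'}^i\setminus S_{B'}^{i+1}|\le\kappa m/3+O(\eta m).
$$
Since $\eta=o(1)$, this is a contradiction.

**Step 3: binary covariates.** Encode each entry of $v$ by two bits, indicating whether it equals $1$ and whether it equals $-1$. Place these bits among the coordinates $3,\dots,p$, and set all other coordinates to zero. Call the result $x(v)$. Generate $(x,\tilde Y)$ as follows.

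- With probability $1/2$, let $(x^{(1)},x^{(2)})$ be uniform on $\{(1,0),(0,1),(1,1)\}$, and let the other coordinates be independent fair bits. Put $\tilde Y:=2x^{(1)}-1$.
- Otherwise, draw $v$ from a uniformly chosen test, let $\tilde Y$ be an independent random sign, and put $x:=x(\tilde Yv)$.

In the first case the covariance matrix has smallest eigenvalue $1/9$. So all eigenvalues of $\operatorname{Cov}(x)$ are at least $1/18$.

Given a linear classifier $f$, define each entry of $w$ as the coefficient of the first bit minus that of the second. If $f(x(v))=1$ and $f(x(-v))=-1$, subtracting the two scores gives $w^Tv>0$. Without a clique, Step 2 thus implies
$$
\mathbb P(f(x)\ne\tilde Y)\ge\frac{\eta}{4s_2}\quad\text{for every linear classifier }f. \tag{A.10}
$$

**Step 4: a clique gives a short decision list.** List the true labels at level $L$, then those at level $L-1$, and so on, followed by $\mathbf o_H,\dots,\mathbf o_0$. In tests (T1)–(T4), the first nonzero entry of $v$ in this order is $1$. For (T4), this holds because the true labels of $B$ and $B'$ have the same image under $\pi$. In (T5) it holds with probability at least $1-Ls_1\nu$.

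Form a decision list that starts with $(1,1),(2,-1)$. Continue with the two bits of each listed coordinate, with outputs $1$ and $-1$ respectively. Its length $s_3$ is polylogarithmic, and its value $Y$ satisfies
$$
\mathbb P(Y\ne\tilde Y)\le Ls_1\nu=o(1/n). \tag{A.11}
$$
Choose $c$ so that $s=\lceil(\log p)^c\rceil$ exceeds both $s_3+\log_2p$ and $s_2\log p/\eta$.

Some rule of the list always applies. The coefficients $py_k2^{s_3-k}$ therefore give $Yx^T\beta^0\ge p$ and $\|\beta^0\|_1\le2^s$. This proves the assertion in Remark 6.2.

**Step 5: an algorithm for cliques.** Suppose that a procedure violates the theorem. Run it on $n$ simulated copies of $(x,\tilde Y)$. Then estimate $\mathbb P(\hat f(x)\ne\tilde Y)$ from $p$ further copies. The estimate is accurate to within $p^{-1/3}$ with probability $1-o(1)$. Report a clique if it is below $\eta/(8s_2)$.

Without a clique, the answer is correct with probability $1-o(1)$, by (A.10). With a clique, the procedure has expected risk below $1/s=o(\eta/s_2)$ on a sample from the decision list. By (A.11) and Markov's inequality, the answer is again correct with probability $1-o(1)$. The exponent of the running time does not depend on $K$, which contradicts Condition C. ∎

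## References

Arora, S., Babai, L., Stern, J. and Sweedyk, Z. (1997). The hardness of approximate optima in lattices, codes, and systems of linear equations. *J. Comput. System Sci.* **54**.

Bach, F. (2010). Self-concordant analysis for logistic regression. *Electron. J. Stat.* **4**.

Bhattacharyya, A., Ghoshal, S. and Saket, R. (2018). Hardness of learning noisy halfspaces using polynomial thresholds. *Proc. COLT*.

Blum, A. (1990). Learning Boolean functions in an infinite attribute space. *Proc. STOC*.

Blumer, A., Ehrenfeucht, A., Haussler, D. and Warmuth, M. (1989). Learnability and the Vapnik–Chervonenkis dimension. *J. ACM* **36**.

Brudnyi, Yu. and Ganzburg, M. (1973). On an extremal problem for polynomials in $n$ variables. *Math. USSR-Izv.* **7**.

Buhai, R.-D., Ding, J. and Tiegel, S. (2024). Computational-statistical gaps for improper learning in sparse linear regression. *Proc. COLT*.

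Bühlmann, P. and van de Geer, S. (2011). *Statistics for High-Dimensional Data*. Springer.

Chandrasekaran, G., Meka, R. and Stavropoulos, K. (2025). Sparse linear regression is easy on random supports. arXiv:2511.06211.

Chen, J., Huang, X., Kanj, I. and Xia, G. (2006). Strong computational lower bounds via parameterized complexity. *J. Comput. System Sci.* **72**.

Cheraghchi, M. (2010). *Applications of Derandomization Theory in Coding*. Ph.D. thesis, EPFL.

Diakonikolas, I., O'Donnell, R., Servedio, R. and Wu, Y. (2011). Hardness results for agnostically learning low-degree polynomial threshold functions. *Proc. SODA*.

Feldman, V. (2014). Open problem: The statistical query complexity of learning sparse halfspaces. *Proc. COLT*.

Foster, D., Karloff, H. and Thaler, J. (2015). Variable selection is hard. *Proc. COLT*.

Gupte, A., Vafa, N. and Vaikuntanathan, V. (2024). Sparse linear regression and lattice problems. arXiv:2402.14645.

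Guruswami, V., Umans, C. and Vadhan, S. (2009). Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM* **56**.

Hancock, T., Jiang, T., Li, M. and Tromp, J. (1996). Lower bounds on learning decision lists and trees. *Inform. and Comput.* **126**.

Kelner, J., Koehler, F., Meka, R. and Rohatgi, D. (2024). Lasso with latents: Efficient estimation, covariate rescaling, and computational-statistical gaps. *Proc. COLT*.

Khot, S. and Saket, R. (2008). On hardness of learning intersection of two halfspaces. *Proc. STOC*.

Klivans, A. and Servedio, R. (2006). Toward attribute efficient learning of decision lists and parities. *J. Mach. Learn. Res.* **7**.

Lin, B. and Zheng, X. (2026). Near-logarithmic inapproximability of parameterized set cover. arXiv:2609.19623.

Lin, H., Mirrokni, V. and Woodruff, D. (2026). The condition-number barrier in sparse least squares. arXiv:2608.02588.

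Littlestone, N. (1988). Learning quickly when irrelevant attributes abound. *Machine Learning* **2**.

Matsumoto, N. and Mazumdar, A. (2025). Learning sparse generalized linear models with binary outcomes via iterative hard thresholding. arXiv:2502.18393.

Negahban, S., Ravikumar, P., Wainwright, M. and Yu, B. (2012). A unified framework for high-dimensional analysis of M-estimators with decomposable regularizers. *Statist. Sci.* **27**.

Plan, Y. and Vershynin, R. (2013). Robust 1-bit compressed sensing and sparse logistic regression: A convex programming approach. *IEEE Trans. Inform. Theory* **59**.

Rivest, R. (1987). Learning decision lists. *Machine Learning* **2**.

Servedio, R. (2000). Computational sample complexity and attribute-efficient learning. *J. Comput. System Sci.* **60**.

Tibshirani, R. (1996). Regression shrinkage and selection via the lasso. *J. Roy. Statist. Soc. Ser. B* **58**.

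van de Geer, S. (2008). High-dimensional generalized linear models and the lasso. *Ann. Statist.* **36**.

van de Geer, S. and Müller, P. (2012). Quasi-likelihood and/or robust estimation in high dimensions. *Statist. Sci.* **27** 469–480.

Zhang, Y., Wainwright, M. and Jordan, M. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. *Proc. COLT*.
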